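\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\Ric{\operatorname{Ric}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\RCD{\mathrm{RCD}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\hg{{\hat g}}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}

\begin{document}

\title[Almost extremal metrics and Ricci curvature]{Almost extremal metrics for the Yamabe invariant and synthetic Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth metric which attains a non-positive Yamabe invariant $\sigma$ is Einstein. We study metrics which almost attain it, on arbitrary closed manifolds of dimension $n\ge3$. When $\sigma<0$, we show that they satisfy the Bochner formula of an Einstein metric up to a small error, with no further geometric assumption. When $\sigma\le0$ and the Sobolev constants are bounded, a maximizing sequence subconverges spectrally to an $\RCD(\sigma/n,n)$ space. If the sequence is uniformly Euclidean, the limit is an $L^\infty$ metric of unit volume on the same manifold. No smallness of the $L^\infty$ bound and no condition on the singular set is required.
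\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a conjecture of Schoen \cite{LM}, in the form given to it by Lee and Tam.

\begin{conj}[Conjecture 1.2 in \cite{LT}]\label{conj}
Let $M^n$ be closed with $\sigma(M)\le0$. An $L^\infty$ metric of unit volume which is smooth and has scalar curvature $\cR\ge\sigma(M)$ outside a closed submanifold of co-dimension at least three is Einstein, and its singularities are removable.
\end{conj}

An $L^\infty$ metric is a measurable metric $g$ with $\Lambda^{-1}h\le g\le\Lambda h$ for some smooth metric $h$ and some $\Lambda$. The Yamabe invariant is
$$
\sigma(M)=\sup_gY(g),\qquad Y(g)=\inf_{\tilde g\in[g]}\mathrm{Vol}(\tilde g)^{\frac2n-1}\int_M\cR(\tilde g)\,dV_{\tilde g}.
$$
If $\sigma(M)\le0$, a smooth metric of unit volume with $\cR\ge\sigma(M)$ is Einstein \cite{Sc}. Such a metric need not exist, but there are always metrics of unit volume with $\cR\ge\sigma(M)-\e$. The variational approach to Einstein metrics \cite{Sc,An}, and the stability questions of Gromov and Sormani \cite{Gr,So}, ask what remains of the Einstein equation in a limit of these metrics. Conjecture \ref{conj} is a model of this problem in which the singular set is given and small. For an actual limit there is no such information.

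Conjecture \ref{conj} with $\cR\ge0$ was proved in dimension three by Li--Mantoulidis \cite{LM}. Cecchini--Frenck--Zeidler \cite{CFZ} found counterexamples in dimensions $n\ge8$. For tori and related manifolds see \cite{Ka,DWWW,WWX,BZ}; synthetic Ricci bounds are used in \cite{DWWW} to remove singularities. Lee and Tam \cite{LT} proved the conjecture for continuous metrics, up to a bi-Lipschitz homeomorphism.

Their proof uses the Ricci flow, as do the results on weak scalar curvature bounds in \cite{BG,LNN,LLS}. This requires the metrics to be almost Euclidean at small scales. Stability theorems without such an assumption, for example \cite{DS,KSX}, concern particular model spaces. As far as we know, no general result derives information on the Ricci curvature of a limit from a scalar curvature bound and an arbitrary $L^\infty$ bound.

For an $L^\infty$ metric $g$, let $d_g(x,y)$ be the supremum of $f(x)-f(y)$ over Lipschitz functions with $|df|_g\le1$ almost everywhere. We say that $\Ric(g)\ge K$ \emph{in the synthetic sense} if $(M,d_g,dV_g)$ is an $\RCD(K,n)$ space whose Dirichlet form is $\int|df|_g^2\,dV_g$. Our first result is the following.

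\begin{thm}\label{t-Linfty}
Let $M^n$, $n\ge3$, be closed with $\sigma_0=\sigma(M)\le0$. Let $h$ be a smooth metric and $\Lambda>1$. Suppose $g_j$ are smooth metrics of unit volume with
$$
\Lambda^{-1}h\le g_j\le\Lambda h,\qquad \cR(g_j)\ge\sigma_0-\e_j,\qquad\e_j\to0.
$$
After passing to a subsequence, there is an $L^\infty$ metric $g$ of unit volume on $M$ such that:
\begin{enumerate}
\item[(i)] $\Ric(g)\ge\sigma_0/n$ in the synthetic sense.
\item[(ii)] $dV_{g_j}\to dV_g$ weakly, and the Laplace eigenvalues of $g_j$ converge to those of $g$. Suitable orthonormal bases of eigenfunctions satisfy $\phi_{i,j}\to\phi_i$ uniformly and $\la d\phi_{a,j},d\phi_{b,j}\ra_{g_j}\to\la d\phi_a,d\phi_b\ra_g$ in $L^1$.
\end{enumerate}
If $g_j$ converges almost everywhere, then its limit is $g$.
\end{thm}

The Ricci bound needs neither a background metric nor a fixed manifold. Let $\mu$ be the Riemannian measure normalized to have total mass one, and consider the Sobolev inequality
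\begin{equation}\label{e-Sob}
\Big\|f-\int f\,d\mu\Big\|_{L^{2n/(n-2)}(\mu)}\le\Lambda\|\nabla f\|_{L^2(\mu)}.
\end{equation}
Distance functions behave badly under scalar curvature bounds \cite{LNN,KX}, so we use convergence of the Laplacians, in the spirit of \cite{KK}. We say that $(M_j,g_j)$ converges \emph{spectrally} to $(X,d,m)$ if each eigenvalue converges and, for suitable orthonormal bases, so does the joint distribution of any finitely many eigenfunctions. If $X$ is a point, this means $\lambda_1\to\infty$.

\begin{thm}\label{t-RCD}
Let $(M_j^n,g_j)$, $n\ge3$, be closed manifolds satisfying \eqref{e-Sob} with a fixed $\Lambda$, and let $\e_j\to0$. Suppose one of the following holds.
\begin{enumerate}
\item[(a)] $\mathrm{Vol}(g_j)=1$, $\sigma(M_j)\to nK<0$ and $\cR(g_j)\ge\sigma(M_j)-\e_j$.
\item[(b)] $M_j$ admits no metric of positive scalar curvature, $\cR(g_j)\ge-\e_j$ and $K=0$.
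\end{enumerate}
Then a subsequence converges spectrally to a compact $\RCD(K,n)$ space.
\end{thm}

There is no spin assumption, and one need not know the value of $\sigma(M)$ or the reason why it is non-positive. The theorem applies, for instance, to arbitrary Riemannian metrics on the $K3$ surface and on complex surfaces of general type which satisfy its bounds.

Both theorems come from an approximate Bochner formula. When $\sigma(M)<0$, it holds without even a Sobolev inequality. Put
$$
\cB(u,\psi)=\int_M\Big(\tfrac12|\nabla u|^2\Delta\psi+\Delta u\,\la\nabla u,\nabla\psi\ra+\psi(\Delta u)^2\Big)d\mu .
$$
By Bochner's formula, $\Ric=Kg$ if and only if $\cB(u,\psi)=\int\psi(|\nabla^2u|^2+K|\nabla u|^2)\,d\mu$ for all $u$ and $\psi$.

\begin{thm}\label{t-Bochner}
For any $n\ge3$, $\sigma_0<0$ and $\eta>0$ there is $\e>0$ with the following property. Let $(M^n,g)$ be closed with $\sigma(M)=\sigma_0$, unit volume and $\cR(g)\ge\sigma_0-\e$. Let $u$ and $\psi\ge0$ be smooth with $|u|,|\Delta u|,\psi,|\Delta\psi|\le1$. Then there is a Lipschitz vector field $V$ with
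$$
\|V-\nabla u\|_{L^2}+\|\dv V-\Delta u\|_{L^2}+\|dV^\flat\|_{L^2}\le\eta
$$
such that
$$
\Big|\cB(u,\psi)-\int_M\psi\Big(|\nabla V|^2+\frac{\sigma_0}n|\nabla u|^2\Big)d\mu\Big|\le\eta .
$$
\end{thm}

The difficulty is that the first variation of the Yamabe constant is controlled only in directions with a bounded derivative in $L^2$. A sequence of rough metrics might have no such directions. We produce them by solving a prescribed mean curvature equation for a graph over $M$ and using the induced metric as a competitor for $\sigma(M)$. The formula for its scalar curvature is the one used by Schoen and Yau for Jang's equation \cite{SY}. Discarding a small set was suggested by the work of Dong and Song \cite{DS}; our sets are small in capacity. The passage from an approximate Bochner inequality to an $\RCD$ limit is similar to that in \cite{CMT}, where a Kato bound on the Ricci curvature is assumed.

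We should say what is not proved. In the limit we obtain the sharp lower Ricci bound, but not the Einstein equation, except in the situation of Corollary \ref{cor}(i). The limit in Theorem \ref{t-RCD} can have dimension less than $n$ in case (b), and we do not know whether this can happen in case (a). Finally, Theorem \ref{t-Linfty} replaces the hypothesis on the singular set in Conjecture \ref{conj} by approximability, so it does not settle that conjecture for $\sigma(M)<0$.

Section \ref{s-prelim} collects preliminary facts. Section \ref{s-graph} contains the two main estimates. Theorems \ref{t-Bochner} and \ref{t-RCD} are proved in Section \ref{s-limit}, and Theorem \ref{t-Linfty} in Section \ref{s-Linfty}. All manifolds are closed and connected.

\section{Preliminaries}\label{s-prelim}

\subsection{Almost extremal sequences}
Integrals and norms $\|\cdot\|_p$ refer to the normalized measure $\mu$, and $\|f\|_{H^1}^2=\|f\|_2^2+\|\nabla f\|_2^2$.

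\begin{defn}
A sequence $(M_j^n,g_j)$ is \emph{almost extremal} if it satisfies (a) of Theorem \ref{t-RCD}, or if it satisfies (b) and $\inf_j\lambda_1(g_j)>0$. We put $\sigma_j=\sigma(M_j)$ in case (a) and $\sigma_j=0$ in case (b).
\end{defn}

The inequality \eqref{e-Sob} is not assumed here. In both cases we may suppose $\sigma_j\le0$ and $\e_j>0$, and we have $\cR(g_j)\ge\sigma_j-\e_j$ and $\sigma_j\to nK$. We usually omit the index $j$. Constants $C$ are independent of $j$, and limits are taken as $j\to\infty$. The Yamabe invariant enters only through the next lemma.

\begin{lma}\label{l-compare}
Let $(M_j,g_j)$ be almost extremal, let $\hg_j$ be any smooth metrics on $M_j$, and let $W=dV_\hg/dV_g$. There are a smooth function $\varphi>0$ and a number $\theta\ge0$ such that $w=\varphi\sqrt W$ satisfies $\|w\|_2=1$ and
\begin{equation}\label{e-compare}
\int\Big(4|d\varphi|_\hg^2W+\big(\cR(\hg)-\cR(g)\big)w^2\Big)+|\sigma_j|\theta\le\e_j+\frac2n|\sigma_j|\int(W-1).
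\end{equation}
In case (a), if $\theta\to0$ and $\|W-1\|_1\to0$, then $\|w-1\|_2\to0$.
\end{lma}

\begin{proof}
Let $p=2n/(n-2)$ and let $\varphi$ be a Yamabe minimizer for $\hg$, normalized by $\int\varphi^2W=1$. By H\"older's inequality,
$$
\theta:=\Big(\int\varphi^pW\Big)^{2/p}-\Big(\int W\Big)^{-2/n}\ge0 .
$$
Since $Y(\hg)\le\sigma_j$ and $4<4(n-1)/(n-2)$,
$$
\int\big(4|d\varphi|_\hg^2+\cR(\hg)\varphi^2\big)W\le-|\sigma_j|\Big(\theta+\Big(\int W\Big)^{-2/n}\Big).
$$
Now \eqref{e-compare} follows from $-\int\cR(g)w^2\le|\sigma_j|+\e_j$ and $1-x^{-2/n}\le\frac2n(x-1)$.

Under the last assumptions, $\int\varphi^pW\to1$. Interpolating $L^2$ between $L^1$ and $L^p$ gives $\liminf\int\varphi W\ge1$. Hence $\|w-\sqrt W\|_2^2=\int(\varphi-1)^2W\to0$. Also $(\sqrt W-1)^2\le|W-1|$.
\end{proof}

A sequence of smooth functions $u_j$ will be called \emph{regular} if $u_j$ and $\Delta u_j$ are uniformly bounded. If $|u|,|\Delta u|\le L$, then integrating $uf^2\Delta u$ by parts gives
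\begin{equation}\label{e-Cacc}
\int|\nabla u|^2f^2\le4L^2\|f\|_{H^1}^2\qquad\text{for all }f\in H^1.
\end{equation}
We also use the following form of the Ricci identity, for Lipschitz vector fields:
\begin{equation}\label{e-Yano}
\int\Ric(Y,Z)=\int\big(\dv Y\dv Z-\tr(\nabla Y\circ\nabla Z)\big).
\end{equation}

\subsection{Gradient estimates and $\RCD$ spaces}
The next statement is the compact case of results of Ambrosio--Gigli--Savar\'e \cite{AGS} and Erbar--Kuwada--Sturm \cite{EKS}. The conditions $\RCD^*$ and $\RCD$ agree here by \cite{CM}.

\begin{thm}\label{t-AGS}
Let $X$ be a compact metrizable space with a probability measure $m$ of full support. Let $\cE$ be a strongly local Dirichlet form on $L^2(m)$ with $\cE(1)=0$, carr\'e du champ $\Gamma$, generator $\Delta$ and semigroup $P_t$. Suppose that every $f\in D(\cE)$ with $\Gamma(f)\le1$ has a continuous representative, and that
$$
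d(x,y)=\sup\{f(x)-f(y):\Gamma(f)\le1\}
$$
is a finite distance inducing the topology. Suppose also that for all $t>0$ and $f\in D(\cE)$,
\begin{equation}\label{e-BL}
\Gamma(P_tf)+\frac2n\Big(\int_0^te^{-2Ks}ds\Big)(\Delta P_tf)^2\le e^{-2Kt}P_t\Gamma(f).
\end{equation}
Then $(X,d,m)$ is an $\RCD(K,n)$ space, and $\cE$ is its Dirichlet form.
\end{thm}

\section{A graph deformation and a first variation formula}\label{s-graph}

For a smooth function $U$ on $(M,g)$, put
$$
\hg=g+dU\otimes dU,\qquad W=\sqrt{1+|\nabla U|^2},\qquad N=\frac{\nabla U}W .
$$
The graph of $U$ in $M\times\mathbb R$ has induced metric $\hg$, second fundamental form $A=\nabla^2U/W$ and mean curvature $H=\dv N$. We have $dV_\hg=W\,dV_g$ and
\begin{equation}\label{e-graph}
\la dU,df\ra_\hg=\frac{N(f)}W,\qquad|dU|_\hg^2=|N|^2=1-W^{-2},\qquad\Delta_\hg U=\frac HW .
\end{equation}
The Gauss equation and the Jacobi equation for vertical translations read
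\begin{align}
\cR(\hg)&=\cR(g)-2\Ric(N,N)+H^2-|A|_\hg^2,\notag\\
\Delta_\hg\log W&=|A|_\hg^2+\Ric(N,N)+|d\log W|_\hg^2+N(H).\label{e-Jacobi}
\end{align}
If $w=\varphi\sqrt W$, integration by parts with respect to $\hg$ gives
$$
\int4|d\varphi|_\hg^2W=\int\Big(4|dw|_\hg^2+w^2\big(2\Delta_\hg\log W-|d\log W|_\hg^2\big)\Big).
$$
When these formulas are combined, the Ricci curvature cancels:
\begin{multline}\label{e-SY}
\int\Big(4|d\varphi|_\hg^2W+\big(\cR(\hg)-\cR(g)\big)w^2\Big)\\
=\int\Big(4|dw|_\hg^2+w^2\big(|A|_\hg^2+|d\log W|_\hg^2+H^2+2N(H)\big)\Big).
\end{multline}

\begin{lma}\label{l-exist}
For every smooth function $v$ there is a smooth solution of $WH=U-v$. It satisfies $|U|\le\sup|v|$.
\end{lma}

\begin{proof}
The equation is $\Delta U-\nabla^2U(N,N)=U-v$. We use the continuity method, replacing $v$ by $sv$, $0\le s\le1$. The linearization is invertible by the maximum principle, which also gives $|U|\le\sup|v|$.

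To bound the gradient, put $k=U-v$. By \eqref{e-graph},
$$
N(H)=\la dk,dU\ra_\hg-k\la d\log W,dU\ra_\hg .
$$
Let $b>0$. At a maximum point of $\log W+bU$ we have $d\log W=-b\,dU$. So \eqref{e-graph} and \eqref{e-Jacobi} give, at that point,
$$
0\ge\Ric(N,N)+b^2|N|^2-|\nabla v|+bk .
$$
If $b$ is large, depending on $g$ and $v$, this forces $|N|^2\le3/4$, that is, $W\le2$. Hence $W\le2e^{2b\sup|v|}$ everywhere. The equation is then uniformly elliptic, and the higher estimates are standard \cite[Chapters 6 and 13]{GT}.
\end{proof}

This gradient bound depends on $g$ and is used only for existence.

\begin{defn}
An \emph{approximate gradient} of a regular sequence $u_j$ is a sequence of Lipschitz vector fields $V_j$, bounded in $H^1$, such that
$$
\|V_j-\nabla u_j\|_2+\|\dv V_j-\Delta u_j\|_2+\|dV_j^\flat\|_2\to0 .
$$
\end{defn}

\begin{prop}\label{p-gradient}On an almost extremal sequence, every regular sequence $u_j$ has an approximate gradient. Moreover, $|\nabla u_j|^2$ is uniformly integrable.
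\end{prop}

\begin{proof}
Let $t=\sqrt{\e_j}$. By Lemma \ref{l-exist} we can solve
$$
WH=k,\qquad k=U-t(u-\Delta u).
$$
Then $|U|+|k|\le Ct$, and hence
\begin{equation}\label{e-area}
\int(W-1)\le\int\frac{|\nabla U|^2}W=-\int UH\le Ct^2 .
\end{equation}

\emph{Step 1: estimates on the graph.} Apply Lemma \ref{l-compare} to $\hg=g+dU\otimes dU$. By \eqref{e-graph} and the equation, $HN(w)=k\la dU,dw\ra_\hg$. Since $|dU|_\hg\le1$ and $\|w\|_2=1$,
\begin{align*}
\int w^2\big(H^2+2N(H)\big)&=-\int w^2H^2-4\int wk\la dU,dw\ra_\hg\\
&\ge-Ct^2-2\int|dw|_\hg^2 .
\end{align*}
Together with \eqref{e-compare}, \eqref{e-SY} and \eqref{e-area}, this gives
\begin{equation}\label{e-main}
\int\Big(|dw|_\hg^2+w^2|A|_\hg^2+w^2|d\log W|_\hg^2\Big)+|\sigma_j|\theta\le Ct^2 .
\end{equation}
In particular $\int|d\varphi|_\hg^2W\le Ct^2$. Multiply $\Delta_\hg U=k/W^2$ by $U\varphi^2$ and integrate with respect to $\hg$. We obtain
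\begin{equation}\label{e-steep}
\int w^2|N|^2=-\int U\Big(\varphi^2\frac k{W^2}+2\varphi\la d\varphi,dU\ra_\hg\Big)W\le Ct^2 .
\end{equation}

\emph{Step 2: a cutoff function.} Let $\kappa=\kappa_0(|\nabla U|)$, where $0\le\kappa_0\le1$ and
$$
\kappa_0(r)=1\ \text{ for }r\le t^{1/2},\qquad\kappa_0(r)=0\ \text{ for }r\ge t^{1/4},\qquad r|\kappa_0'(r)|\le\frac C{|\log t|}.
$$
On $\Omega=\{|\nabla U|\le t^{1/4}\}$ the metrics $g$ and $\hg$ are uniformly equivalent. So \eqref{e-area} and \eqref{e-main} imply
\begin{equation}\label{e-Omega}
\int_\Omega\big(|\nabla w|^2+w^2|\nabla^2U|^2+|\nabla U|^2\big)\le Ct^2 .
\end{equation}
Where $\kappa<1$ we have $|N|^2\ge t/2$. Thus $\int_{\{\kappa<1\}}(1+w^2)\le Ct$ by \eqref{e-area} and \eqref{e-steep}. It follows that $\|\kappa w\|_2\to1$, while $\|\nabla(\kappa w)\|_2\le Ct^{1/2}$ by \eqref{e-Omega}.

We claim that $\|w-1\|_2\to0$. In case (b) this follows from the Poincar\'e inequality applied to $\kappa w$. In case (a) it follows from \eqref{e-area}, \eqref{e-main} and the last statement of Lemma \ref{l-compare}.

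Put $\zeta=\kappa\min\{w,1\}$. By the claim and \eqref{e-Omega},
\begin{equation}\label{e-zeta}
\|1-\zeta\|_{H^1}\to0,\qquad t^{-1}\big\||\nabla\zeta||\nabla U|\big\|_2\le Ct^{1/4}+\frac C{|\log t|}\to0 .
\end{equation}

\emph{Step 3: the vector field.} Let $V=t^{-1}\zeta\nabla U$. In this step $o(1)$ denotes terms which tend to zero in $L^2$. By \eqref{e-zeta},
$$
\nabla V=t^{-1}\zeta\nabla^2U+o(1).
$$
Hence $dV^\flat=o(1)$, and $V$ is bounded in $H^1$ by \eqref{e-Omega}.

The function $y=t^{-1}U-u$ is uniformly bounded, and $t^{-1}k=y+\Delta u$. Since $\Delta U=k+\nabla^2U(N,N)$ and $|N|^2\le t^{1/2}$ on $\Omega$,
$$
\dv(V-\nabla u)=y+o(1).
$$
By \eqref{e-Cacc} and \eqref{e-zeta}, $(1-\zeta)\nabla u=o(1)$. Therefore
$$
\nabla(\zeta y)=V-\nabla u+o(1).
$$
Multiply the first of these equations by $\zeta y$ and integrate by parts. This gives $\|V-\nabla u\|_2^2+\|y\|_2^2\to0$, so $V$ is an approximate gradient.

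Finally, $\int|\nabla u|^2|V|^2\le C$ by \eqref{e-Cacc}. At a point where $|\nabla u|>B$, either $|V|\ge B/2$ or $|\nabla u|\le2|V-\nabla u|$. Hence
$$
\int_{\{|\nabla u|>B\}}|\nabla u|^2\le CB^{-2}+4\|V-\nabla u\|_2^2,
$$
which proves the uniform integrability.
\end{proof}

Next we show that the Einstein equation holds asymptotically when it is tested on $H^1$ vector fields.

\begin{prop}\label{p-Einstein}
On an almost extremal sequence, let $Y_j$ be Lipschitz vector fields which are bounded in $H^1$. Then there are Lipschitz functions $0\le\xi_j\le1$ such that
$$
\|1-\xi_j\|_{H^1}+\big\||Y_j||\nabla\xi_j|\big\|_2\to0,\qquad\int\xi_j^2\,(\Ric-Kg)(Y_j,Y_j)\to0 .
$$
\end{prop}

\begin{proof}
\emph{Step 1.} Suppose $Z_j$ are Lipschitz vector fields with
\begin{equation}\label{e-form}
|Z|\le C,\qquad\int f^2|\nabla Z|^2\le C\|f\|_{H^1}^2\quad\text{for all }f\in H^1 .
\end{equation}
We show that $\int(\Ric-Kg)(Z,Z)\to0$. Approximating each $Z_j$ in $W^{1,p}$ with $p>n$, we may assume that it is smooth. By \eqref{e-Yano} and \eqref{e-form},
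\begin{equation}\label{e-Ricform}
\Big|\int f_1f_2\Ric(Z,Z)\Big|\le C\|f_1\|_{H^1}\|f_2\|_{H^1}.
\end{equation}

Let $s=\pm\sqrt{\e_j}$, and define $\hg$ by $\hg^{-1}=g^{-1}-sZ\otimes Z$. Its relative volume density is
$$
W=(1-s|Z|^2)^{-1/2}=1+\tfrac s2|Z|^2+O(s^2).
$$
The difference $T$ of the two Levi-Civita connections satisfies $|T|\le C|s||\nabla Z|$, and
$$
\cR(\hg)=\hg^{ab}\big(\Ric_{ab}+\nabla_cT^c_{ab}-\nabla_aT^c_{cb}+T^c_{cd}T^d_{ab}-T^c_{ad}T^d_{cb}\big).
$$
Take $\varphi$, $w$ and $\theta$ from Lemma \ref{l-compare}. Integrating the terms with $\nabla T$ by parts, we get
\begin{multline*}
\int\big(\cR(\hg)-\cR(g)\big)w^2\\
\ge-s\int w^2\Ric(Z,Z)-\int|\nabla w|^2-Cs^2\int w^2|\nabla Z|^2 .
\end{multline*}
Moreover, for large $j$,
$$
4|d\varphi|_\hg^2W=|2dw-w\,d\log W|_\hg^2\ge2|\nabla w|^2-Cs^2w^2|\nabla Z|^2 .
$$
Thus \eqref{e-compare} and \eqref{e-form} give
\begin{multline}\label{e-variation}
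\|\nabla w\|_2^2+|\sigma_j|\theta-s\int\Big(w^2\Ric(Z,Z)-\frac{\sigma_j}n|Z|^2\Big)\\
\le\e_j+Cs^2\big(1+\|\nabla w\|_2^2\big).
\end{multline}
By \eqref{e-Ricform}, this implies $\|\nabla w\|_2^2+|\sigma_j|\theta\to0$. So $\|w-1\|_{H^1}\to0$, by Lemma \ref{l-compare} in case (a) and by the Poincar\'e inequality in case (b). Using \eqref{e-Ricform} again, $\int(w^2-1)\Ric(Z,Z)\to0$. Dividing \eqref{e-variation} by $|s|$ and using both signs of $s$ proves the assertion.

\emph{Step 2.} Fix $B\ge3$. Let $\beta=\beta_0(|Y|)$, where $\beta_0=1$ on $[0,B]$, $\beta_0=0$ on $[B^2,\infty)$, and $\beta_0$ is affine in $\log r$ in between. Then $Y'=\beta Y$ satisfies $|Y'|\le B^2$ and $|\nabla Y'|\le2|\nabla Y|$, and
$$
\|1-\beta\|_{H^1}+\big\||Y||\nabla\beta|\big\|_2\le C/\log B .
$$
Let $q\in C^1$ be the weak solution of
$$
q-\Delta q=1+B^{-5}|\nabla Y'|^2 .
$$
Then $q\ge1$. Testing with $1-q^{-1}$ gives
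$$
\|1-q^{-1}\|_{H^1}^2\le B^{-5}\|\nabla Y'\|_2^2\le CB^{-5}.
$$
Testing with $f^2q^{-1}$ gives
$$
\int f^2\Big(\frac{|\nabla Y'|^2}{B^5q}+\frac{|\nabla q|^2}{2q^2}\Big)\le2\|f\|_{H^1}^2 .
$$

Put $\xi=\beta/q$. By the last inequality, $Z=\xi Y=Y'/q$ satisfies \eqref{e-form}, with a constant depending on $B$. So $\int\xi^2(\Ric-Kg)(Y,Y)\to0$ for each fixed $B$. On the other hand,
$$
\|1-\xi\|_{H^1}+\big\||Y||\nabla\xi|\big\|_2\le C/\log B+CB^{-1/2},
$$
with $C$ independent of $B$. The proposition follows by letting $B=B_j\to\infty$ slowly enough.
\end{proof}

\section{Limits of almost extremal metrics}\label{s-limit}

Theorem \ref{t-Bochner} follows by contradiction from the next statement, which also covers case (b).

\begin{prop}\label{p-Bochner}
On an almost extremal sequence, let $u_j$ and $\psi_j\ge0$ be regular. Then $u_j$ has an approximate gradient $V_j$ such that
\begin{equation}\label{e-Bochner}
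\cB(u_j,\psi_j)-\int\psi_j\big(|\nabla V_j|^2+K|\nabla u_j|^2\big)\to0 .
\end{equation}
In particular,
\begin{equation}\label{e-BE}
\liminf_{j\to\infty}\Big[\cB(u_j,\psi_j)-\int\psi_j\Big(\frac{(\Delta u_j)^2}n+K|\nabla u_j|^2\Big)\Big]\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Let $V$ be any approximate gradient of $u$. By \eqref{e-Yano},
\begin{multline*}
\int\psi\Ric(V,V)=\int\Big(\psi(\dv V)^2+\la V,\nabla\psi\ra\dv V\\
-\psi\tr(\nabla V\circ\nabla V)-\la\nabla_VV,\nabla\psi\ra\Big).
\end{multline*}
By \eqref{e-Cacc} applied to $\psi$, the product $|V||\nabla\psi|$ is bounded in $L^2$. Up to errors tending to zero, we may therefore replace $\dv V$ by $\Delta u$, $\tr(\nabla V\circ\nabla V)$ by $|\nabla V|^2$, and $\nabla_VV$ by $\frac12\nabla|V|^2$. After the last term is integrated by parts, the undifferentiated factors $V$ on the right can be replaced by $\nabla u$. Hence
\begin{equation}\label{e-preBochner}
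\cB(u,\psi)-\int\psi\big(|\nabla V|^2+\Ric(V,V)\big)\to0 .
\end{equation}

Let $V^0$ be given by Proposition \ref{p-gradient}. Suppose first that $\psi\ge c$ for a constant $c>0$. Then $Y=\sqrt\psi\,V^0$ is bounded in $H^1$. Take $\xi$ from Proposition \ref{p-Einstein} and put $V=\xi V^0$. We have $\||V^0||\nabla\xi|\|_2\to0$, and $\|(1-\xi)\nabla u\|_2\to0$ by \eqref{e-Cacc}. So $V$ is again an approximate gradient. Since $\int\psi(\Ric-Kg)(V,V)\to0$, \eqref{e-preBochner} gives \eqref{e-Bochner}.

In general, apply this to $\psi+c$. The terms containing $c$ are $O(c)$ for large $j$, because $\limsup\|\nabla V\|_2\le\limsup\|\nabla V^0\|_2$. It remains to let $c=c_j\to0$ slowly enough. Finally, \eqref{e-BE} follows from $n|\nabla V|^2\ge(\dv V)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-RCD}]
By \eqref{e-Sob}, $\lambda_1(g_j)\ge\Lambda^{-2}$, so the sequence is almost extremal. Let $\phi_{i,j}$, $i\ge0$, be an orthonormal basis of eigenfunctions in $L^2(\mu_j)$, with non-decreasing eigenvalues $\lambda_{i,j}$. The Sobolev inequality bounds the heat kernel by $Ct^{-n/2}$ for $t\le1$, see \cite{Da}. Consequently
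\begin{equation}\label{e-Weyl}
i\le C(1+\lambda_{i,j})^{n/2},\qquad|\phi_{i,j}|\le C(1+\lambda_{i,j})^{n/4}.
\end{equation}

\emph{Step 1: the limit space.} Pass to a subsequence so that $\lambda_{i,j}\to\lambda_i\in[0,\infty]$ for all $i$, and let $I=\{i:\lambda_i<\infty\}$. For $i\in I$ the sequence $\phi_{i,j}$ is regular. The maps $\Phi_j=(\phi_{i,j})_{i\in I}$ take values in a fixed product $Q$ of compact intervals. We may assume that $(\Phi_j)_*\mu_j$ converges weakly to a probability measure $m$. Let $X$ be its support. The coordinate functions $\phi_i$ are orthonormal in $L^2(m)$.

By the uniform integrability in Proposition \ref{p-gradient}, we may also assume that for all $a,b\in I$,
$$
(\Phi_j)_*\big(\la\nabla\phi_{a,j},\nabla\phi_{b,j}\ra\mu_j\big)\to\Gamma_{ab}\,m\quad\text{weakly},\qquad\Gamma_{ab}\in L^1(m).
$$

Let $F$ be a cylinder function on $Q$, that is, a smooth function of finitely many coordinates. Then $F_j=F\circ\Phi_j$ is bounded in $H^1$. Its components with $\lambda_{i,j}>B$ therefore have total squared norm at most $C/B$. By \eqref{e-Weyl}, Parseval's identity passes to the limit. So $(\phi_i)_{i\in I}$ is an orthonormal basis of $L^2(m)$. Define a closed form by
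$$
\cE\Big(\sum c_i\phi_i\Big)=\sum\lambda_ic_i^2 .
$$
We write $P_t$ for the heat semigroups on both $M_j$ and $X$.

\emph{Step 2: locality.} We claim that for every cylinder function,
\begin{equation}\label{e-local}
\cE(F)=\int\Gamma(F)\,dm,\qquad\Gamma(F):=\sum_{a,b}\partial_aF\,\partial_bF\,\Gamma_{ab}.
\end{equation}
The integral on the right is $\lim\int|\nabla F_j|^2$. For $s>0$ we have
$$
\int|\nabla F_j|^2=-\int P_sF_j\,\Delta F_j-\int(F_j-P_sF_j)\Delta F_j .
$$
If $F=\sum c_i\phi_i$, the first term converges to $\sum\lambda_ie^{-s\lambda_i}c_i^2$ by \eqref{e-Weyl}. In the second term, $\Delta F_j$ is uniformly integrable by the chain rule and Proposition \ref{p-gradient}. The factor $F_j-P_sF_j$ is uniformly bounded, with $L^2$ norm at most $C\sqrt s$. So the second term tends to zero as $s\to0$, uniformly in $j$. This proves \eqref{e-local}.

The cylinder functions form a core of $\cE$, since they contain the $\phi_i$, and $\Gamma$ satisfies the chain rule on them. Hence $\cE$ is a strongly local Dirichlet form with carr\'e du champ $\Gamma$.

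\emph{Step 3: the gradient estimate.} Let $u$ be a finite linear combination of the $\phi_i$, let $F\ge0$ be a cylinder function, and let $s>0$. By \eqref{e-Weyl}, the eigenfunction expansions of $\psi_j=P_sF_j\ge0$ and of $\Delta\psi_j$ converge in the supremum norm, uniformly in $j$. In particular $\psi_j$ is regular. Put $u_j=u\circ\Phi_j$, and note that
$$
\cB(u_j,\psi_j)=\int\Big(\tfrac12|\nabla u_j|^2\Delta\psi_j-\psi_j\la\nabla u_j,\nabla\Delta u_j\ra\Big).
$$
We can pass to the limit in \eqref{e-BE}. With $\psi=P_sF$, we obtain
$$
\int\Big(\tfrac12\Gamma(u)\Delta\psi-\psi\,\Gamma(u,\Delta u)\Big)dm\ge\int\psi\Big(\frac{(\Delta u)^2}n+K\Gamma(u)\Big)dm .
$$

Let $G(s)=\int P_sF\;\Gamma(P_{t-s}u)\,dm$. Applying the last inequality to $P_{t-s}u$ and then using Jensen's inequality, we get
$$
G'(s)\ge2KG(s)+\frac2n\int F\,(\Delta P_tu)^2dm\qquad\text{for }0<s<t .
$$
Since $F$ is arbitrary, integration in $s$ proves \eqref{e-BL} for $f=u$. By density, \eqref{e-BL} holds for all $f\in D(\cE)$.

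\emph{Step 4: the distance.} By \eqref{e-Weyl}, $P_t$ has a continuous kernel on $X\times X$. So \eqref{e-BL} with $f=\phi_i$ shows that $\Gamma(\phi_i)$ is bounded.

Let $\mathcal L$ be the set of $f\in D(\cE)$ with $\Gamma(f)\le1$ and $\int f\,dm=0$. It is bounded in $L^2(m)$, so $P_t\mathcal L$ is precompact in $C(X)$ for each $t>0$. For $f\in\mathcal L$ and $t\le1$, \eqref{e-BL} gives $|\Delta P_tf|\le Ct^{-1/2}$, and hence $|P_tf-f|\le C\sqrt t$. Thus $\mathcal L$ itself is a precompact subset of $C(X)$.

It follows that the function $d$ in Theorem \ref{t-AGS} is finite and continuous. It separates points because the $\phi_i$ do. Since $X$ is compact, $d$ induces its topology. By Theorem \ref{t-AGS}, $(X,d,m)$ is an $\RCD(K,n)$ space with eigenvalues $\lambda_i$ and eigenfunctions $\phi_i$. The spectral convergence holds by construction.
\end{proof}

\section{Uniformly Euclidean metrics}\label{s-Linfty}

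For general uniformly equivalent metrics, the limit of the volume forms need not be the volume form of the metric defined by the limit of the Laplacians. Proposition \ref{p-gradient} excludes this for almost extremal metrics.

\begin{proof}[Proof of Theorem \ref{t-Linfty}]
The bounds $\Lambda^{-1}h\le g_j\le\Lambda h$ imply \eqref{e-Sob} with a uniform constant. So Theorem \ref{t-RCD} applies with $K=\sigma_0/n$, and we keep the notation of its proof. By the min-max principle all $\lambda_i$ are finite.

By the De Giorgi--Nash estimate, we may assume that each $\phi_{i,j}$ converges uniformly, and weakly in $H^1(M)$. Then $\Phi_j$ converges to a continuous map $\Phi:M\to Q$. We may also assume that $\mu_j=dV_{g_j}$ converges weakly to a measure $\mu_\infty$ comparable to $dV_h$. Then $\Phi_*\mu_\infty=m$ and $\Phi(M)=X$.

\emph{Step 1: the limit metric.} The argument with Parseval's identity, applied to smooth functions $f$ on $M$, shows that the $\phi_i\circ\Phi$ form an orthonormal basis of $L^2(\mu_\infty)$. We use $\Phi$ to identify this space with $L^2(m)$. Fatou's lemma gives $\cE(f)\le C\int|df|_h^2\,d\mu_\infty$ for smooth $f$. The reverse inequality, with another constant, holds for finite combinations of the $\phi_i$ by weak lower semicontinuity. Hence $D(\cE)=H^1(M)$ and the two forms are comparable.

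For smooth $\chi$ and $f$ and for $\ell>0$, the chain rule gives
$$
\cE(\chi\cos\ell f)+\cE(\chi\sin\ell f)=\cE(\chi)+\ell^2\int\chi^2\Gamma(f)\,d\mu_\infty .
$$
Letting $\ell\to\infty$ in the comparison of the forms, we find
$$
C^{-1}|df|_h^2\le\Gamma(f)\le C|df|_h^2\quad\text{almost everywhere.}
$$
By locality and the chain rule, $\Gamma(f)=|df|_g^2$, where $g$ is the $L^\infty$ metric given in local coordinates by $g^{ab}=\Gamma(x^a,x^b)$.

In particular, $\Gamma(f)$ is bounded exactly when $f$ is Lipschitz on $M$. Each such $f$ descends to a continuous function on $X$, so $\Phi$ is injective. It identifies $(M,d_g,\mu_\infty)$ with the $\RCD(K,n)$ space $(X,d,m)$.

\emph{Step 2: strong convergence.} Choose any $n$ of the sequences $\phi_{i,j}$, and denote them by $u_j^1,\dots,u_j^n$ and their limits by $u^1,\dots,u^n$. On an oriented coordinate ball write
$$
du_j^1\wedge\dots\wedge du_j^n=J_j\,dV_{g_j}.
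$$
Let $V_j^a$ be approximate gradients of $u_j^a$. For fixed $B$, the truncated fields $V_j^a/\max\{1,|V_j^a|/B\}$ are bounded in $L^\infty\cap H^1$. Their inner products and their determinant with respect to $g_j$ are therefore functions bounded in $H^1$, and these are precompact in $L^2$ by Rellich's theorem. The truncation changes $V_j^a$ on a set of measure at most $CB^{-2}$.

Thus, along a subsequence, $\la du_j^a,du_j^b\ra_{g_j}$ and $J_j$ converge in measure. The inner products are uniformly integrable and their weak limits are known. Hence
\begin{equation}\label{e-strong}
\la du_j^a,du_j^b\ra_{g_j}\to\la du^a,du^b\ra_g\quad\text{in }L^1 .
\end{equation}
The limit $J$ of $J_j$ satisfies $J^2=\det\la du^a,du^b\ra_g$.

\emph{Step 3: the limit volume.} The $u^a$ are Lipschitz. By \eqref{e-strong}, there is $B$ such that $(|du_j^a|_h-B)_+\to0$ in $L^1$. By Lipschitz truncation \cite{Zh}, there are uniformly Lipschitz functions $\tilde u_j^a$ which agree with $u_j^a$ outside sets of measure tending to zero. They converge uniformly to $u^a$.

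Their Jacobians with respect to $dV_{g_j}$ are uniformly bounded and converge to $J$ in measure. The weak continuity of Jacobians now gives
$$
du^1\wedge\dots\wedge du^n=J\,d\mu_\infty .
$$
On the other hand, $|du^1\wedge\dots\wedge du^n|=|J|\,dV_g$ by the formula for $J^2$. So $\mu_\infty=dV_g$ on the set where $du^1,\dots,du^n$ are independent.

The span of the $\phi_i$ is dense in $H^1(M)$, so their differentials span the cotangent space almost everywhere. Therefore $\mu_\infty=dV_g$ on $M$. This proves (i) and (ii), and shows that $g$ has unit volume.

Finally, suppose $g_j\to g'$ almost everywhere. Then $\mu_\infty=dV_{g'}$, and the weak form of the eigenvalue equation passes to the limit. So the $\phi_i$ form a basis of eigenfunctions of $g'$, with eigenvalues $\lambda_i$. Hence $\cE$ is the Dirichlet form of $g'$, and $g=g'$.
\end{proof}

\begin{cor}\label{cor}
In the situation of Theorem \ref{t-Linfty}, the following hold.
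\begin{enumerate}
\item[(i)] If $g$ is continuous, and smooth outside a compact set $\Sigma$ of upper Minkowski dimension less than $n-2$, then $g$ is Einstein outside $\Sigma$. As a metric space, $(M,g)$ is isometric to a smooth Einstein manifold.
\item[(ii)] If $\sigma_0=0$, the universal cover of $(M,d_g)$ is the product of a Euclidean space and a compact space, and $\pi_1(M)$ is virtually abelian.
\end{enumerate}
\end{cor}

\begin{proof}
Where $g$ is smooth, the synthetic bound is the classical one, so $\cR(g)\ge\sigma_0$ there. Since $g$ has unit volume, (i) follows from \cite[Theorem 1.1]{LT}. Statement (ii) is the Cheeger--Gromoll theorem for compact $\RCD(0,n)$ spaces \cite{MW}.
\end{proof}

\begin{rem}
Suppose $M$ admits no metric of positive scalar curvature and $\pi_1(M)$ is not virtually abelian. Then for each $h$ and $\Lambda$ there is $\e>0$ such that every smooth metric between $\Lambda^{-1}h$ and $\Lambda h$ has $\cR<-\e$ somewhere. This is immediate if $\sigma(M)<0$, and follows from Corollary \ref{cor}(ii) if $\sigma(M)=0$.
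\end{rem}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).

\bibitem{An} M. T. Anderson, \emph{Canonical metrics on 3-manifolds and 4-manifolds}, arXiv:math/0511034.

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BG} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).

\bibitem{CMT} G. Carron, I. Mondello and D. Tewodrose, \emph{Limits of manifolds with a Kato bound on the Ricci curvature}, Geom. Topol. 28 (2024).

\bibitem{CM} F. Cavalletti and E. Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).

\bibitem{CFZ} S. Cecchini, G. Frenck and R. Zeidler, \emph{Positive scalar curvature with point singularities}, arXiv:2407.20163.

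\bibitem{DWWW} X. Dai, C. Wang, L. Wang and G. Wei, \emph{Singular metrics with nonnegative scalar curvature and RCD}, preprint, 2024.

\bibitem{Da} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. 239 (2025).

\bibitem{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gr} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{KK} A. Kasue and H. Kumura, \emph{Spectral convergence of Riemannian manifolds}, Tohoku Math. J. 46 (1994).

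\bibitem{Ka} D. Kazaras, \emph{Desingularizing positive scalar curvature 4-manifolds}, arXiv:1905.05306.

\bibitem{KSX} D. Kazaras, A. Song and K. Xu, \emph{Scalar curvature and volume entropy of hyperbolic 3-manifolds}, preprint, 2023.

\bibitem{KX} D. Kazaras and K. Xu, \emph{Codimension 2 drawstrings with scalar curvature lower bounds}, arXiv:2501.09149.

\bibitem{LLS} M.-C. Lee, F. Litzinger and M. Simon, \emph{Spaces with distributional scalar curvature bounded from below: optimal regularity and positive mass}, arXiv:2606.23272.

\bibitem{LNN} M.-C. Lee, A. Naber and R. Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023).

\bibitem{LT} M.-C. Lee and L.-F. Tam, \emph{Continuous metrics and a conjecture of Schoen}, arXiv:2111.05582.

\bibitem{LM} C. Li and C. Mantoulidis, \emph{Positive scalar curvature with skeleton singularities}, Math. Ann. 374 (2019).

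\bibitem{MW} A. Mondino and G. Wei, \emph{On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space}, J. Reine Angew. Math. 753 (2019).

\bibitem{Sc} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981).

\bibitem{So} C. Sormani, \emph{Conjectures on convergence and scalar curvature}, in Perspectives in scalar curvature, World Scientific, 2023.

\bibitem{WWX} J. Wang, J. Wang and Z. Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.

\bibitem{Zh} K. Zhang, \emph{A construction of quasiconvex functions with linear growth at infinity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 19 (1992).

\end{thebibliography}

\end{document}
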